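\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\def\para#1{\vskip .4\baselineskip\noindent{\bf #1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{hyp}{Hypothesis}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\begin{frontmatter}
\title{Localization of Lyapunov Vectors in One-Dimensional Lattice Systems
Perturbed by Multiplicative Noise}
\author{Claude}
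\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations going back to the 1980s indicate that the most unstable perturbation of a
one-dimensional chaotic lattice system occupies a number of sites that does not grow with
the system. This paper proves this dynamic localization for systems with smooth
multiplicative noise of any positive strength. A vector on a ring of $L$ sites is
multiplied alternately by arbitrary real band matrices and by independent random diagonal
matrices. At every time $T\ge C\log L$, the sites holding at most a fraction $\eps$ of its
squared norm hold together an expected fraction at most $C\eps^\kappa$. The constants
depend only on the band width and on the noise. No positivity, homogeneity, boundedness or
mixing is required of the matrices. It follows that the leading singular vectors of a noisy
coupled map lattice with any finite-range nonlinearity are localized uniformly in $L$, and
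so is the leading Lyapunov vector whenever the top exponent is simple. The proof rests on
two new moment inequalities for signed sums over lattice paths.
\end{abstract}
\end{frontmatter}

\section{Introduction}
A standard model of space-time chaos is the coupled map lattice
\begin{equation}\label{cml0}
X_t(x)=F_x(X_{t-1}),\qquad x\in\Lambda=\Z/L\Z,
\end{equation}
in which $F_x$ depends only on the coordinates within distance $r$ of $x$. An infinitesimal
perturbation evolves by $v_t=\nabla F(X_{t-1})v_{t-1}$ and typically aligns with the
leading Lyapunov vector. The spatial profile of a vector $v\neq0$ and its participation
number are
$$
\rho_v(x)=\frac{v(x)^2}{\sum_z v(z)^2},\qquad
\mathcal N(v)=\Big(\sum_x\rho_v(x)^2\Big)^{-1}.
$$
Thus $\mathcal N(v)=N$ if $v$ is spread evenly over $N$ sites.

Kaneko \cite{Kan86} and Giacomelli and Politi \cite{GP91} observed numerically that the
leading Lyapunov vector is concentrated in a small region, which wanders in time. Pikovsky
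and Kurths \cite{PK94} and Pikovsky and Politi \cite{PP98,PP01} explained this by
replacing the chaotic multipliers with noise and comparing $\log|v_t|$ with a
Kardar--Parisi--Zhang interface. Their theory predicts that this \emph{dynamic
localization} is a general feature of one-dimensional systems, whatever the form of the
coupling. In particular, $\mathcal N$ should stay of order one as $L\to\infty$. For further
simulations see \cite{Mor12,PLP13,SPRL07}, and see \cite{PLR09} for singular vectors.

The rigorous theory concerns nonnegative matrices. With diffusive coupling and independent
positive multipliers, $v_t$ is the partition function of a directed polymer. Exponential
decay of the normalized partition function implies localization of the endpoint on average
over time \cite{CH02,CSY03}, and in one dimension this decay occurs at every noise strength
\cite{CV06,Lac10}. Bates and Chatterjee \cite{BC20}, extending Vargas \cite{Var07}, proved
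that the mass carried by small atoms is then negligible on average over time. There are
extensions to general reference walks \cite{Bat18}, to other graphs \cite{CSZ21} and to
independent nonnegative random matrices \cite{Yos10}; see also \cite{JL24}. Results at a
fixed time are available for some solvable polymers \cite{CN16,DZ22}. Weights with phases
were treated on trees in \cite{DES93}. The Jacobians of a nonlinear system, however, have
entries of both signs, and little is known about their correlations. To our knowledge,
localization uniform in $L$ has not been proved in such a setting.

In this work we study the recursion
\begin{equation}\label{main}
v_t(x)=D_{t,x}\sum_{y\in\Lambda}A_t(x,y)\,v_{t-1}(y),\qquad t\ge1,\ x\in\Lambda,
\end{equation}
where the $A_t$ are arbitrary real matrices of range $r$ and the $D_{t,x}$ are independent
random variables with smooth densities. One may take $D_{t,x}$ Gaussian with mean $1$ and
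any variance $\sigma^2>0$.

The results are the following. For every initial vector and every $T\ge C\log L$,
\begin{equation}\label{intro-main}
\E\sum_x\rho_{v_T}(x)\1_{\{\rho_{v_T}(x)\le\eps\}}\le C\eps^\kappa
\qquad\text{for all }\eps>0,
\end{equation}
with $C,\kappa>0$ independent of $L$, $T$, $v_0$ and the matrices (Theorem \ref{thm-loc}).
So at most $1/\eps$ sites carry all but an expected fraction $C\eps^\kappa$ of the squared
norm, and the participation numbers are tight. A bound of the same form holds for the
leading left and right singular vectors of the matrix product (Theorem \ref{thm-sv}).
Because the matrices are arbitrary, we can condition on the orbit of a nonlinear system.
This gives localization for every system \eqref{cml0} composed with suitable random maps at
each site, without any information on the statistics of the orbit (Theorem \ref{thm-cml}).
The time scale $\log L$ is optimal, and \eqref{intro-main} is false in dimensions $d\ge3$.

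The main difficulty is cancellation. The value $v_T(x)$ is a sum over paths with signed
coefficients, so there is no polymer measure and no monotonicity in the noise. We work
with moments of such sums. First we show that the $L^1$ norm of any such sum is
exponentially smaller than its $L^2$ norm. This is where dimension one enters. It implies
that moments of order close to $2$ come from rare events, on which distant groups of paths
hardly interfere. From this we deduce that the logarithm of the $\lambda$-th moment is
uniformly convex for $\lambda$ near $2$. Finally, we trace each site back along a dominant
line of ancestors. A site of small weight can contribute to \eqref{intro-main} only if
its line has recently grown unusually fast. Convexity then forces fast growth over twice as
long a time, and so on, until the event is too rare to occur anywhere in $\Lambda$.

Section \ref{sec:for} fixes the assumptions and introduces path sums. The two moment
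inequalities are proved in Sections \ref{sec:int} and \ref{sec:cvx}, and localization in
Section \ref{sec:loc}. Section \ref{sec:lya} treats singular vectors and nonlinear systems.
Section \ref{sec:hig} gives counterexamples for short times and high dimensions, and
Section \ref{sec:con} lists what remains open. An appendix contains the estimates that
involve a single multiplier.

\section{Formulation}\label{sec:for}
Fix an integer $r\ge1$ and a number $M\ge1$. The letters $c,C$ denote positive constants
that depend only on $r$ and $M$ and may change from line to line. We write $|v|$ for the
Euclidean norm of a vector, $\|f\|_\lambda=(\E|f|^\lambda)^{1/\lambda}$ for a random
variable $f$, and $G(z)=\min\{1,z^2\}$.

\para{The noise and the matrices.}
Let $\D$ be the class of probability laws on $\R$ with a density $q^2$, where
$q\in C^2(\R)$, $q\ge0$, and
\begin{equation}\label{class}
\int_\R(1+z^6)\big(q(z)^2+q'(z)^2+q''(z)^2\big)\,dz\le M.
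\end{equation}
Every nondegenerate normal or log-normal law belongs to $\D$ for some $M$. So does every
law for which $q$ is $C^2$ with compact support.

\begin{hyp}\label{hyp1}
The multipliers $D_{t,x}$ are independent, and their laws, which need not be equal, belong
to $\D$. The vector $v_0$ and the real matrices $A_t$ are deterministic, and $A_t(x,y)=0$
when $\dist(x,y)>r$.
\end{hyp}

We write $D_t$ for the diagonal matrix with entries $D_{t,x}$, so that
$v_t=D_tA_tv_{t-1}$. Localization is measured by
$$
\m_\eps(v)=\sum_x\rho_v(x)\1_{\{\rho_v(x)\le\eps\}},\qquad \m_\eps(0)=0.
$$
Condition \eqref{class} is used only through the next lemma, proved in the appendix.

\begin{lem}\label{lem-one}
Let $D$ have a law in $\D$ with density $q^2$. Let $\alpha,\beta\in\R$ and
$\lambda\in[1,2]$.
\begin{itemize}
\item[{\rm(i)}] We have $\E D^4\le C$, $\Var D\ge c$, and
\begin{gather*}
\E|\alpha D+\beta|^{-1/2}\le C|\alpha|^{-1/2},\qquad
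\E|\alpha D+\beta|^\lambda\ge c|\alpha|^\lambda,\\
\E\, G(\alpha D+\beta)\ge c\,\E\, G(\alpha D).
\end{gather*}
\item[{\rm(ii)}] Let $\xi=(D-\E D)/\sqrt{\Var D}$. There are $b\in(0,1]$, depending only
on $M$, and a measurable $\phi:\R\to[-1,1]$ such that $\E\phi(D)=\E[\phi(D)\xi]=0$ and
$\E[\phi(D)\xi^2]=b$.
\item[{\rm(iii)}] For $|a|\le1$ let $q_a(z)=e^{a/2}q(e^az)$, and let
$\chi=\min\{1,q_aq_{-a}/q^2\}$ on $\{q>0\}$. Then
$$
\E\big[|\alpha D+\beta|^\lambda\chi(D)\big]\ge(1-Ca^2)\,\E|\alpha D+\beta|^\lambda .
$$
\end{itemize}
\end{lem}

\para{Path sums.}
Let $\Gamma_n$ be the set of $\gamma:\{0,\dots,n\}\to\Z$ with $\gamma_0=0$ and
$|\gamma_t-\gamma_{t-1}|\le r$. We identify $\gamma$ with the set of points
$(t,\gamma_t)$, $1\le t\le n$. Row $t$ is the set $\{t\}\times\Z$.

\begin{deff}
A \emph{path sum} of length $n\ge1$ is a random variable
$$
f=\sum_{\gamma\in\Gamma_n}c_\gamma\prod_{e\in\gamma}D_e ,
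$$
where the $c_\gamma$ are real numbers and the $D_e$ are independent with laws in $\D$. The
root $(0,0)$ may be translated to any other point. If some $c_\gamma\ne0$, we call $f$
nonzero and put $\psi_f(\lambda)=\log\E|f|^\lambda$.
\end{deff}

A path sum is an affine function of each multiplier. No relation between its coefficients
is assumed.

\begin{lem}\label{lem-apriori}
If $f$ is a nonzero path sum of length $n$, then $f\ne0$ a.s., $\psi_f$ is smooth and
convex on $(-1/2,4)$, and
$$
\|f\|_4\le e^{Cn}\|f\|_2,\qquad \psi_f''(\lambda)\le Cn^2\quad(0\le\lambda\le2).
$$
\end{lem}

\begin{proof}
Normalize $f$ so that $\max_\gamma|c_\gamma|=1$, and let $\gamma$ attain the maximum. Since
$|\Gamma_n|=(2r+1)^n$, we have $\|f\|_4\le e^{Cn}$. Let $f_0=f$, and let $f_t$ be the
coefficient of $D_{t,\gamma_t}$ in $f_{t-1}$. Then $f_n=c_\gamma$, and Lemma
\ref{lem-one}(i) gives $\E|f_{t-1}|^{-1/2}\le C\,\E|f_t|^{-1/2}$. Hence
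$\E|f|^{-1/2}\le e^{Cn}$. By monotonicity of power means, $|\psi_f|\le Cn$ on $[-1/2,4]$.
This proves all claims but the last. The number $\psi_f''(\lambda)$ is the variance of
$Y=\log|f|$ under the probability proportional to $|f|^\lambda d\PP$. For
$\lambda\in[0,2]$, the mean of $e^{|Y|/2}$ under this probability is at most $e^{Cn}$.
Therefore the mean of $Y^2$ is at most $Cn^2$.
\end{proof}

\section{Intermittency of path sums}\label{sec:int}

\begin{thm}\label{thm-gap}
There is $\lambda_0\in(1,2)$, depending only on $r$ and $M$, such that every path sum of
length $n$ satisfies
$$
\|f\|_1\le Ce^{-cn}\|f\|_\lambda\qquad(\lambda_0\le\lambda\le2).
$$
\end{thm}

Two auxiliary results are needed. Write $D_e=\bar D_e+\sigma_e\xi_e$, where $\xi_e$ has
mean $0$ and variance $1$. Expanding the products gives the orthogonal decomposition
\begin{equation}\label{chaos}
f=\sum_S\hat f(S)\prod_{e\in S}\xi_e,\qquad
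\hat f(S)=\sum_{\gamma\supset S}c_\gamma\prod_{e\in S}\sigma_e
\prod_{e\in\gamma\setminus S}\bar D_e .
\end{equation}
Only subsets of paths occur. The first lemma says that $f$ is concentrated on sets of size
proportional to $n$. It begins with Parseval's identity and the Cauchy--Schwarz inequality,
a combination used in \cite{NY21} to bound from below the noise felt by a total mass. It
then uses the divergence of $\sum1/g$ across a light cone, as in the path detection
problem of \cite{ACHZ08}.

\begin{lem}\label{lem-degree}
There is $\delta=\delta(r,M)\in(0,1)$ such that
$\sum_{|S|<\delta n}\hat f(S)^2\le2^{1-\delta n}\|f\|_2^2$.
\end{lem}

\begin{proof}
Let $\|f\|_2=1$. For $B\subset\{1,\dots,n\}$, let $\nu(B)$ be the sum of $\hat f(S)^2$ over
the sets $S$ whose set of occupied rows is $B$. Then $\nu$ is a probability measure. For
such an $S$ and $t\notin B$, formula \eqref{chaos} gives
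$$
\hat f(S)=\sum_y\frac{\bar D_{t,y}}{\sigma_{t,y}}\,\hat f\big(S\cup\{(t,y)\}\big).
$$
Suppose that $B\cup\{0\}$ meets $\{t-g,\dots,t-1\}$. Then at most $2rg+1$ terms of this sum
are nonzero. The Cauchy--Schwarz inequality and summation over $S$ yield
\begin{equation}\label{insert}
\nu(B\cup\{t\})\ge\frac{c_0}{g}\,\nu(B).
\end{equation}

Choose $g_0$ with $c_0\sum_{g=1}^{g_0}1/g\ge8$. Put $\delta=1/(g_0+1)$ and
$N=\lfloor\delta n\rfloor$. If $|B|\le N$, the complement of $B$ has at least $Ng_0$
elements. Given $\mathbf g=(g_1,\dots,g_N)\in\{1,\dots,g_0\}^N$, add to $B$, one after
another, the elements of the complement with ranks $g_1,\ g_1+g_2,\ \dots,\ g_1+\dots+g_N$.
Call the result $B_{\mathbf g}$. At the $i$-th addition \eqref{insert} applies with
$g=g_i$. Hence $\sum_{\mathbf g}\nu(B_{\mathbf g})\ge8^N\nu(B)$. The set $B_{\mathbf g}$
has at most $2N$ elements, and together with its subset $B$ it determines $\mathbf g$. So
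each set arises from at most $4^N$ pairs $(B,\mathbf g)$. Summing over $B$ gives
$8^N\nu\{|B|\le N\}\le4^N$.
\end{proof}

The second lemma is a form of the classical fact that a Lipschitz function is nearly affine
at most scales \cite{Dor85}. The use we make of it is related to the absence of directed
crossings in fractal percolation \cite{Cha95,CPP97}.

\begin{lem}\label{lem-tube}
Let $K\ge2$ be an integer, $J=K^4$, and let $n$ be a multiple of $K^J$. There are families
$\mathcal U_1,\dots,\mathcal U_J$ of subsets of $\{1,\dots,n\}\times\Z$ with
$$
|\mathcal U_j|\le(2rK+3)^{n/K^j},\qquad |U|\le7rK^{j-1}n\quad(U\in\mathcal U_j),
$$
such that each $\gamma\in\Gamma_n$ satisfies $|\gamma\setminus U|\le n/K$ for some $j$ and
some $U\in\mathcal U_j$.
\end{lem}

\begin{proof}
Let $\gamma^j$ be the piecewise linear function on $[0,n]$ that interpolates $\gamma$ at the
multiples of $K^j$. The derivatives $(\gamma^j-\gamma^{j-1})'$, $1\le j\le J$, are
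orthogonal in $L^2[0,n]$, and their squared norms add up to at most $r^2n$. So for some $j$
the $L^1$ norm of $(\gamma^j-\gamma^{j-1})'$ is at most $rn/K^2$. Since
$\gamma^j-\gamma^{j-1}$ vanishes at the multiples of $K^j$,
$$
\sum_{t=1}^n|\gamma^j(t)-\gamma^{j-1}(t)|\le K^j\,\frac{rn}{K^2}=rK^{j-1}\,\frac nK .
$$
Thus $|\gamma^j(t)-\gamma^{j-1}(t)|\le rK^{j-1}$ for all but at most $n/K$ integers $t$.
Also $|\gamma_t-\gamma^{j-1}(t)|\le rK^{j-1}$ for all $t$.

Round the values of $\gamma^j$ at the multiples of $K^j$ down to multiples of $K^{j-1}$,
and interpolate linearly to obtain $\tilde\gamma$. Then
$|\tilde\gamma-\gamma^j|\le K^{j-1}$, and each of the $n/K^j$ increments of $\tilde\gamma$
has at most $2rK+3$ possible values. The sets
$U=\{(t,y):1\le t\le n,\ |y-\tilde\gamma(t)|\le3rK^{j-1}\}$ have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gap}]
Let $\|f\|_2=1$. We first replace $f^2$ by a sum of nonnegative terms. Take $\phi_e$ from
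Lemma \ref{lem-one}(ii). Introduce labels $\omega_e\in\{-1,1\}$ so that the pairs
$(D_e,\omega_e)$ are independent and $\PP(\omega_e=1\mid D_e)=(1+\phi_e(D_e))/2$. The labels
are then uniform, $\E[\xi_e\mid\omega_e]=0$ and $\E[\xi_e^2\mid\omega_e]=1+b\omega_e$.
Consequently
$$
W:=\E[f^2\mid\omega]=\sum_S\hat f(S)^2\prod_{e\in S}(1+b\omega_e),
\qquad \|f\|_1\le\E\sqrt W .
$$
We estimate $\E\sqrt W$ by coarse graining and change of measure, in the manner of
\cite{Lac10}.

Let $K\ge2/\delta$ be an integer to be chosen, and assume for now that $K^J$ divides $n$. By
Lemma \ref{lem-tube}, we can assign each $S$ with $\hat f(S)\ne0$ and $|S|\ge\delta n$ to
one pair $(j,U)$ with $U\in\mathcal U_j$ and $|S\cap U|\ge\delta n/2$. Split
$W=W_0+\sum_{j,U}W_{j,U}$ accordingly, where $W_0$ collects the sets with $|S|<\delta n$.
Lemma \ref{lem-degree} gives $\E W_0\le2^{1-\delta n}$.

Let $\Omega=\sum_{e\in U}\omega_e$ and $0<a\le1$. Since
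$\E[(1+b\omega_e)e^{-a\omega_e}]=(1-b\tanh a)\cosh a$,
\begin{align*}
\E\sqrt{W_{j,U}}&\le\big(\E e^{a\Omega}\big)^{1/2}\big(\E[W_{j,U}e^{-a\Omega}]\big)^{1/2}
\le(\cosh a)^{|U|}(1-b\tanh a)^{\delta n/4}\\
&\le\exp\Big(\tfrac72\,a^2rK^{j-1}n-\tfrac18\,ab\delta n\Big).
\end{align*}
With $a=b\delta/(56rK^{j-1})$, the last expression equals $\exp(-c_1Kn/K^j)$, where
$c_1=b^2\delta^2/(896r)$. Fix $K$ so large that $c_1K\ge1+\log(2rK+3)$. Subadditivity of
the square root gives
$$
\|f\|_1\le2^{(1-\delta n)/2}+\sum_{j=1}^Je^{-n/K^j}\le Ce^{-cn}.
$$

For general $n\ge K^J$, let $n'$ be the largest multiple of $K^J$ not exceeding $n$. Given
the rows after $n'$, the variable $f$ is a path sum of length $n'$. Apply the bound
conditionally and use Jensen's inequality. The case $n<K^J$ is absorbed into $C$. This
proves the theorem for $\lambda=2$.

Finally, define $\tau$ by $1/2=(1-\tau)/\lambda_0+\tau/4$. H\"older's inequality and Lemma
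\ref{lem-apriori} give $\|f\|_2\le e^{Cn\tau/(1-\tau)}\|f\|_{\lambda_0}$. Since $\tau\to0$
as $\lambda_0\to2$, the theorem follows for $\lambda_0$ close enough to $2$.
\end{proof}

\section{Strict convexity of moments}\label{sec:cvx}

\para{Splitting a path sum.}
We first show that if the paths are sorted by their approximate position in one row, then
the moments of the pieces add up with a small relative error, whatever the signs.

\begin{prop}\label{prop-split}
There is $\ell_0=\ell_0(r,M)$ with the following property. Let $\ell\ge\ell_0$ be an
integer, $f$ a nonzero path sum of length $n$, and $1\le t\le n-\ell$. Suppose that
$\gamma_t$ lies in a fixed interval $Y$ of at most $3r\ell$ sites whenever $c_\gamma\ne0$.
For $I\subset\Z$, let $f_I$ be the part of $f$ formed by the paths with $\gamma_t\in I$.
Given any three exponents in $[\lambda_0,2]$, there is a partition $\mathcal I$ of $\Z$ into
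intervals of $\ell$ sites such that each of these exponents $\lambda$ satisfies
\begin{equation}\label{split}
\Big|\E|f|^\lambda-\sum_{I\in\mathcal I}\E|f_I|^\lambda\Big|\le C\ell^{-1/2}\,\E|f|^\lambda .
\end{equation}
\end{prop}

\begin{proof}
Write $f=\sum_{y\in Y}D_{t,y}u_y$, where $u_y$ does not involve row $t$. Put
$w=\lceil\ell^{1/6}\rceil$ and $m_y=\E|u_y|^\lambda$. Let $\mathcal H$ be generated by the
multipliers outside the rows $t+1,\dots,t+w$. Given $\mathcal H$, the variable $u_y$ is a
path sum of length $w$ rooted at $(t,y)$, and $u_y,u_z$ are independent if $|y-z|>2rw$.
Since $\lambda/2\le1$, Theorem \ref{thm-gap} gives
$$
\E\big[|u_y|^{\lambda/2}\mid\mathcal H\big]\le
\big(\eta\,\E[|u_y|^\lambda\mid\mathcal H]\big)^{1/2},\qquad\eta=Ce^{-cw}.
$$
It follows that
\begin{equation}\label{pairs}
\E|u_yu_z|^{\lambda/2}\le
\begin{cases}
\eta\,(m_y+m_z)/2&\text{if }|y-z|>2rw,\\
(m_y+m_z)/2&\text{always}.
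\end{cases}
\end{equation}

Next we compare $\sum m_y$ with $\E|f|^\lambda$. Integrating over row $t$ and using Lemma
\ref{lem-one}(i), we get $\E|f|^\lambda\ge c\,\E\max_y|u_y|^\lambda$. If $Y'$ is the
intersection of $Y$ with a residue class modulo $2rw+1$, then
$$
\max_{y\in Y}|u_y|^\lambda\ge\sum_{y\in Y'}|u_y|^\lambda
-\sum_{y,z\in Y',\ y<z}|u_yu_z|^{\lambda/2}.
$$
By \eqref{pairs}, the right side has mean at least $(1-3r\ell\eta)\sum_{Y'}m_y$. For large
$\ell$ we have $3r\ell\eta\le1/2$. Summing over the residue classes yields
\begin{equation}\label{sum-m}
\sum_{y\in Y}m_y\le Cw\,\E|f|^\lambda .
\end{equation}

For real numbers with $|a_2|\le|a_1|$ and $1\le\lambda\le2$,
$$
\big||a_1+a_2|^\lambda-|a_1|^\lambda-|a_2|^\lambda\big|
\le5|a_1|^{\lambda-1}|a_2|\le5|a_1a_2|^{\lambda/2}.
$$
Induction and the subadditivity of $|\cdot|^{\lambda/2}$ give
$\big||\sum a_i|^\lambda-\sum|a_i|^\lambda\big|\le5\sum_{i<j}|a_ia_j|^{\lambda/2}$. Apply
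this to the $f_I$, use subadditivity again, and integrate over row $t$. The left side of
\eqref{split} is then at most $C\sum\E|u_yu_z|^{\lambda/2}$, where the sum is over the
pairs $y<z$ in different intervals of $\mathcal I$.

Choose $\mathcal I$ uniformly among the $\ell$ possible partitions. A pair with
$|y-z|\le2rw$ is separated with probability at most $2rw/\ell$. By \eqref{pairs} and
\eqref{sum-m}, the average of the left side of \eqref{split} is at most
$$
C\Big(\ell\eta+\frac{w^2}{\ell}\Big)\sum_ym_y\le C\ell^{-1/2}\,\E|f|^\lambda .
$$
So for some $\mathcal I$ the three relative errors add up to at most $3C\ell^{-1/2}$.
\end{proof}

\para{The convexity estimate.}
After repeated splitting, each piece lives in a corridor. Dilating all multipliers in the
corridor multiplies the piece by a constant, regardless of signs. We combine two opposite
dilations by the Cauchy--Schwarz inequality, a device familiar from proofs of the
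Mermin--Wagner theorem; compare \cite{Pfi81}.

\begin{thm}\label{thm-cvx}
For every nonzero path sum $f$ of length $n$ and all $\lambda_0\le\mu<\nu\le2$,
$$
\psi_f(\mu)+\psi_f(\nu)-2\psi_f\Big(\frac{\mu+\nu}2\Big)\ge c(\nu-\mu)^6n-1 .
$$
\end{thm}

\begin{proof}
Put $\lambda=(\mu+\nu)/2$ and $\zeta=(\nu-\mu)/2$. Let $\ell\ge\ell_0$ be a large integer
to be chosen, and let $k=\lfloor n/\ell\rfloor$. Assume first that $k\ge1$.

Apply Proposition \ref{prop-split} to $f$ in row $\ell$, then to each nonzero piece in row
$2\ell$, and so on up to row $(k-1)\ell$, always with the exponents $\mu,\lambda,\nu$. This
is allowed because a path lying in a given interval of $\ell$ sites stays in a given
interval of $3r\ell$ sites for the next $\ell$ steps. We obtain $f=\sum g$, a finite sum of
path sums, with
\begin{equation}\label{pieces}
\Big|\log\sum_g\E|g|^p-\psi_f(p)\Big|\le Ck\ell^{-1/2},\qquad p\in\{\mu,\lambda,\nu\}.
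\end{equation}
In the rows $1,\dots,k\ell$, a piece $g$ involves only the multipliers in a set $U$ with
$|U|\le3rk\ell^2$. It is homogeneous of degree $k\ell$ in these multipliers.

Fix $g$, let $q_e^2$ be the density of $D_e$, and let $0<a\le1$. Define $q_{e,\pm a}$ and
$\chi_e$ as in Lemma \ref{lem-one}(iii). Below, $\int$ denotes integration against Lebesgue
measure in the variables $(z_e)_{e\in U}$, together with expectation over the rows after
$k\ell$. The substitutions $z\mapsto e^{\pm a}z$ give
$$
\E|g|^\nu=e^{\nu ak\ell}\int|g|^\nu\prod_{e\in U}q_{e,a}^2,\qquad
\E|g|^\mu=e^{-\mu ak\ell}\int|g|^\mu\prod_{e\in U}q_{e,-a}^2 .
$$
Use the Cauchy--Schwarz inequality, and then apply Lemma \ref{lem-one}(iii) to one
multiplier at a time. For small $a$ this gives
$$
\big(\E|g|^\mu\,\E|g|^\nu\big)^{1/2}
\ge e^{\zeta ak\ell}\,\E\Big[|g|^\lambda\prod_{e\in U}\chi_e(D_e)\Big]
\ge e^{\zeta ak\ell-Ca^2k\ell^2}\,\E|g|^\lambda .
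$$
Take $a$ to be a small constant multiple of $\zeta/\ell$. The exponent is then at least
$c_2\zeta^2k$, with $0<c_2\le1$. Sum over $g$, apply the Cauchy--Schwarz inequality to the
sum, and use \eqref{pieces}. The result is
$$
\psi_f(\mu)+\psi_f(\nu)-2\psi_f(\lambda)\ge k\big(2c_2\zeta^2-C\ell^{-1/2}\big).
$$
Choose $\ell=\lceil C'\zeta^{-4}\rceil$ with $C'=C'(r,M)$ large. The left side is then at
least $c_2\zeta^2k$. By convexity this also holds when $k=0$. Since $k\ge n/\ell-1$, the
theorem follows.
\end{proof}

\section{Localization}\label{sec:loc}

\begin{thm}\label{thm-loc}
There are $C,\kappa>0$, depending only on $r$ and $M$, such that under Hypothesis
\ref{hyp1} the solution of \eqref{main} satisfies
$$
\E\,\m_\eps(v_T)\le C\eps^\kappa\qquad\text{for all }L\ge1,\ T\ge C\log L,\ \eps>0 .
$$
\end{thm}

The proof occupies this section. We first set up a coarse description of the paths that end
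at time $T$ and prove two lemmas about it.

\para{Skeletons.}
We cut time, backwards from $T$, into windows of slowly increasing length. Put
$$
n_i=\lceil\sqrt i\,\rceil,\qquad s_k=\sum_{i=1}^kn_i,\qquad t_k=T-s_k,\qquad
N_k=\prod_{i=1}^k(2rn_i+1),
$$
with $t_0=T$. We only consider $k\ge2$ such that
\begin{equation}\label{room}
s_k<T\quad\text{and}\quad 4rs_k<L .
\end{equation}
Note that $ck^{3/2}\le s_k\le Ck^{3/2}$ and $N_k\le e^{Ck\log k}$. Let $\Phi_i$ be the
product of the matrices $D_tA_t$ over $t_i<t\le t_{i-1}$, ordered so that
$v_{t_{i-1}}=\Phi_iv_{t_i}$. By \eqref{room}, each entry $\Phi_i(z',z)$ is a path sum of
length $n_i$ rooted at $(t_i,z)$.

A \emph{skeleton} of depth $k$ is a sequence $\mathbf y=(y_0,\dots,y_k)$ in $\Lambda$ for
which all the path sums $f_i=\Phi_i(y_{i-1},y_i)$ are nonzero. This is a deterministic
condition, and it implies $\dist(y_{i-1},y_i)\le rn_i$. So at most $N_k$ skeletons have a
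given $y_0$. The $f_i$ are independent. Define
$$
a_{\mathbf y}=v_{t_k}(y_k)\prod_{i=1}^kf_i,\qquad
S_{\mathbf y}=\sum_{i=1}^k\log|f_i|,\qquad
\Psi_{\mathbf y}=\sum_{i=1}^k\psi_{f_i}.
$$
Let $\PP_\lambda$ be the law of $(f_1,\dots,f_k)$ reweighted by
$e^{\lambda S_{\mathbf y}-\Psi_{\mathbf y}(\lambda)}$, and let $\E_\lambda$ be its
expectation. Under $\PP_\lambda$ the $f_i$ remain independent, and $S_{\mathbf y}$ has mean
$\Psi_{\mathbf y}'(\lambda)$ and variance $\Psi_{\mathbf y}''(\lambda)$. We drop the index
$\mathbf y$ when no confusion can arise.

If $v_T(x)\ne0$, its \emph{ancestral skeleton} is defined as follows. Put $y_0=x$, and let
$y_i$ maximize $|\Phi_i(y_{i-1},z)v_{t_i}(z)|$ over $z$, with ties broken by a fixed rule.
Then $|v_{t_{i-1}}(y_{i-1})|\le(2rn_i+1)|f_i|\,|v_{t_i}(y_i)|$. Hence the ancestral
skeleton of depth $k$ satisfies
\begin{equation}\label{ancestor}
|v_T(x)|\le N_k|a_{\mathbf y}| .
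\end{equation}
The ancestral skeletons of $x$ of different depths extend one another.

\begin{lem}\label{lem-dev}
Let $\mathbf y$ be a skeleton of depth $k$, let $\lambda_0\le\mu<\nu\le2$, and put
$\Delta=c(\nu-\mu)^6s_k-k$, with $c$ from Theorem \ref{thm-cvx}. Then
\begin{align}
\PP_\lambda\big(S>\Psi'(\nu)\big)&\le e^{-\Delta}\qquad(0\le\lambda\le\mu),\label{dev1}\\
\PP_\lambda\big(S\le\Psi'(\mu)\big)&\le e^{-\Delta}\qquad(\nu\le\lambda\le2).\label{dev2}
\end{align}
\end{lem}

\begin{proof}
By the exponential Chebyshev inequality, the two probabilities are at most
$$
\exp\Big(-\int_\lambda^\nu(u-\lambda)\Psi''(u)\,du\Big)\quad\text{and}\quad
\exp\Big(-\int_\mu^\lambda(\lambda-u)\Psi''(u)\,du\Big),
$$
respectively. Both integrals are at least
$$
\int_\mu^\nu\min\{u-\mu,\nu-u\}\,\Psi''(u)\,du
=\Psi(\mu)+\Psi(\nu)-2\Psi\Big(\frac{\mu+\nu}2\Big).
$$
Theorem \ref{thm-cvx}, applied to each $f_i$, bounds this below by $\Delta$.
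\end{proof}

\para{Comparison with the rest of the ring.}
To avoid division by zero, fix $\iota>0$ and put
$$
p(x)=\frac{v_T(x)^2}{\iota+|v_T|^2}.
$$
No bound below depends on $\iota$. Given $x$ and $k$, let $\G$ be generated by the
multipliers outside the cone $\{(t,z):t_k<t\le T,\ \dist(z,x)\le r(T-t)\}$, and let
$$
Z=\Big(\iota+\sum_{z:\ \dist(z,x)>2rs_k}v_T(z)^2\Big)^{1/2}.
$$
Since the matrices have range $r$, the variable $Z$ involves no multiplier $D_{t,z}$ with
$t_k\le t\le T$ and $\dist(z,x)\le r(T-t)$. In particular, $Z$ is $\G$-measurable, and so
is $v_{t_k}$. For a skeleton of depth $k$ with $y_0=x$, the vector $(f_1,\dots,f_k)$ is
independent of $\G$. For such a skeleton put
$$
h=\log\frac{Z}{|v_{t_k}(y_k)|},\qquad
B_{\mathbf y}=\min_{0\le\lambda\le2}e^{\Psi(\lambda)-\lambda h},
$$
and let $\lambda_*$ be the least minimizer. These are $\G$-measurable, and
$|a_{\mathbf y}|/Z=e^{S-h}$. If $v_{t_k}(y_k)=0$, then $\mathbf y$ is not ancestral, and we
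set $B_{\mathbf y}=0$.

We always have $p(x)\le G(v_T(x)/Z)$. By \eqref{ancestor}, on the event that $\mathbf y$ is
the ancestral skeleton of $x$,
\begin{equation}\label{p-bound}
p(x)\le N_k^2\,G(e^{S-h})\le N_k^2\,e^{\lambda_*(S-h)}
=N_k^2\,B_{\mathbf y}\,e^{\lambda_*S-\Psi(\lambda_*)} .
\end{equation}
The next lemma removes the dependence on $L$. Its sum runs over all skeletons of depth $k$,
with all starting points.

\begin{lem}\label{lem-budget}
We have $\sum_{\mathbf y}\E B_{\mathbf y}\le e^{Ck\log k}$.
\end{lem}

\begin{proof}
Fix a skeleton with $y_0=x$. On $\{v_{t_k}(y_k)\ne0\}$, Cram\'er's change of measure gives
$$
\E\big[G(a_{\mathbf y}/Z)\mid\G\big]
=B_{\mathbf y}\,\E_{\lambda_*}\exp\big(-\lambda_*(S-h)_+-(2-\lambda_*)(h-S)_+\big),
$$
where $h$ and $\lambda_*$ are held fixed on the right. If $\lambda_*>0$ then
$\Psi'(\lambda_*)\le h$, and if $\lambda_*<2$ then $\Psi'(\lambda_*)\ge h$. So the exponent
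is at least $-2|S-\Psi'(\lambda_*)|$. By Lemma \ref{lem-apriori},
$\Psi''(\lambda_*)\le C\sum_{i\le k}n_i^2\le Ck^2$. Jensen's inequality now gives
\begin{equation}\label{cramer}
\E\,G(a_{\mathbf y}/Z)\ge e^{-Ck}\,\E B_{\mathbf y}.
\end{equation}

Expand $v_T(x)$ as a sum over paths from time $0$ to time $T$. Let $g_i$ be the part formed
by the paths that visit $(t_0,y_0),\dots,(t_i,y_i)$. Then $g_0=v_T(x)$ and
$g_k=a_{\mathbf y}$. For $1\le i\le k$ we have $t_i\ge1$ and
$$
g_i=\alpha D_{t_i,y_i},\qquad g_{i-1}=\alpha D_{t_i,y_i}+\beta,
$$
where none of $\alpha,\beta,Z$ involves $D_{t_i,y_i}$. Lemma \ref{lem-one}(i) gives
$\E\,G(g_{i-1}/Z)\ge c\,\E\,G(g_i/Z)$. Together with \eqref{cramer}, this yields
$$
\E B_{\mathbf y}\le e^{Ck}\,\E\,G(v_T(x)/Z).
$$
Since $\min\{1,u\}\le2u/(1+u)$ for $u\ge0$,
$$
G(v_T(x)/Z)\le2\sum_{z:\ \dist(z,x)\le2rs_k}p(z).
$$
The sum of the right side over $x$ is at most $2(4rs_k+1)$, because $\sum_zp(z)\le1$. There
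are at most $N_k$ skeletons for each $x$, and the lemma follows.
\end{proof}

\para{Completion of the proof of Theorem \ref{thm-loc}.}
If $\eps<L^{-2}$, then $\m_\eps\le L\eps\le\eps^{1/2}$. Also $\m_\eps\le1$ always. So we may
assume $L^{-2}\le\eps\le\eps_0$ for a small constant $\eps_0$. Take equally spaced numbers
$\lambda_0<\theta_\infty<\theta_0<\bar\theta<2$, and put
$$
k_0=\big\lceil(\log(1/\eps))^{2/3}\big\rceil,\qquad k_j=2^jk_0,\qquad
\theta_j=\theta_\infty+(\theta_0-\theta_\infty)2^{-j/20}.
$$
Let $j_*$ be the least $j\ge0$ with $k_j\ge C_1(\log L)^{2/3}$, where $C_1$ is fixed in
Step 1. Since $\eps\ge L^{-2}$, we have $s_{k_{j_*}}\le C_2\log L$, with $C_2$ depending
only on $C_1$. We choose $\eps_0$ after $C_1$; making it small makes both $k_0$ and $L$ as
large as we please. Then \eqref{room} holds for all $k\le k_{j_*}$ as soon as
$T>C_2\log L$.

Let $H_j(x)$ be the event that $v_T(x)\ne0$ and that the ancestral skeleton $\mathbf y$ of
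$x$ of depth $k_j$ satisfies $S_{\mathbf y}>\Psi_{\mathbf y}'(\theta_j)$. Then
\begin{equation}\label{three}
\sum_x\E\big[p(x);\,v_T(x)\neq0,\ \rho_{v_T}(x)\le\eps\big]
\le R_{\rm last}+\sum_{j=0}^{j_*-1}R_j+R_{\rm first},
\end{equation}
where
\begin{gather*}
R_{\rm last}=\sum_x\PP\big(H_{j_*}(x)\big),\qquad
R_j=\sum_x\E\big[p(x);\,H_j(x)\setminus H_{j+1}(x)\big],\\
R_{\rm first}=\sum_x\E\big[p(x);\,\{0<p(x)\le\eps\}\setminus H_0(x)\big].
\end{gather*}

\smallskip\noindent\emph{Step 1: the largest scale.}
Let $k=k_{j_*}$. Use \eqref{dev1} with $\lambda=0$, $\mu=\lambda_0$, $\nu=\theta_{j_*}$, and
take a union bound over skeletons. For large $k_0$,
$$
R_{\rm last}\le LN_ke^{-cs_k+k}\le L\exp(-c_3k^{3/2}),
$$
where $c_3$ does not depend on $C_1$. Fix $C_1$ with $c_3C_1^{3/2}\ge2$. Then
$R_{\rm last}\le\exp(-c_3k_0^{3/2}/2)$.

\smallskip\noindent\emph{Step 2: passing from one scale to the next.}
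Let $\mathbf y$ be a skeleton of depth $k=k_{j+1}$ with $y_0=x$, and let $\mathbf y'$ be
its initial part of depth $k_j$. Consider the event that $\mathbf y$ is ancestral and that
$H_j(x)\setminus H_{j+1}(x)$ occurs. On this event
$S_{\mathbf y}\le\Psi_{\mathbf y}'(\theta_{j+1})$, so the function
$u\mapsto uS_{\mathbf y}-\Psi_{\mathbf y}(u)$ is nonincreasing on $[\theta_{j+1},2]$. We may
therefore replace $\lambda_*$ by $\lambda=\min\{\lambda_*,\theta_{j+1}\}$ in the last
expression of \eqref{p-bound}. Given $\G$, the expectation of $p(x)$ on this event is thus
at most
$$
N_k^2B_{\mathbf y}\,\PP_\lambda\big(S_{\mathbf y'}>\Psi_{\mathbf y'}'(\theta_j)\big).
$$
The marginal of $\PP_\lambda$ on the first $k_j$ windows is the tilted law associated with
$\mathbf y'$. So \eqref{dev1} applies with $\mu=\theta_{j+1}$ and $\nu=\theta_j$. Here
$$
(\theta_j-\theta_{j+1})^6s_{k_j}\ge c\,2^{-3j/10}(2^jk_0)^{3/2}=c\,2^{6j/5}k_0^{3/2}.
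$$
Sum over $\mathbf y$ and use Lemma \ref{lem-budget}. For large $k_0$, uniformly in $j$,
$$
R_j\le\exp\big(C\,2^jk_0\log(2^{j+1}k_0)-c\,2^{6j/5}k_0^{3/2}\big)
\le\exp\big(-\tfrac c2\,2^{6j/5}k_0^{3/2}\big).
$$
Hence $\sum_jR_j\le C\exp(-ck_0^{3/2})$.

\smallskip\noindent\emph{Step 3: the smallest scale.}
Let $\mathbf y$ be a skeleton of depth $k=k_0$ with $y_0=x$. Consider the event that
$\mathbf y$ is ancestral, $p(x)\le\eps$, and $S\le\Psi'(\theta_0)$. There are two cases,
both $\G$-measurable. If $\lambda_*\le\bar\theta$, then on this event the first inequality
of \eqref{p-bound} gives
$$
p(x)\le\eps^{1-\lambda_*/2}\big(N_k^2e^{2(S-h)}\big)^{\lambda_*/2}
\le\eps^{1-\bar\theta/2}N_k^2\,e^{\lambda_*(S-h)} .
$$
The right side has conditional mean $\eps^{1-\bar\theta/2}N_k^2B_{\mathbf y}$. If
$\lambda_*>\bar\theta$, then by \eqref{p-bound} and \eqref{dev2} the conditional expectation
of $p(x)$ on the event is at most
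$$
N_k^2B_{\mathbf y}\,\PP_{\lambda_*}\big(S\le\Psi'(\theta_0)\big)
\le N_k^2B_{\mathbf y}\,e^{-cs_k+k}.
$$
By Lemma \ref{lem-budget},
$$
R_{\rm first}\le e^{Ck_0\log k_0}\big(\eps^{1-\bar\theta/2}+\exp(-ck_0^{3/2})\big).
$$

\smallskip
We have $k_0^{3/2}\ge\log(1/\eps)$, while $k_0\log k_0=o(\log(1/\eps))$ as $\eps\to0$. The
three steps therefore bound \eqref{three} by $C\eps^\kappa$ for some $\kappa\in(0,1/2]$.
Letting $\iota\downarrow0$ and using monotone convergence finishes the proof. \qed

\begin{rem}\label{rem-pn}
If $\mathcal N(v)\ge N$, then $\max\rho_v\le N^{-1/2}$, and so $\m_{N^{-1/2}}(v)=1$. Hence
$$
\PP\big(v_T\ne0,\ \mathcal N(v_T)\ge N\big)\le CN^{-\kappa/2}.
$$
The same deduction applies to the vectors considered in Section \ref{sec:lya}.
\end{rem}

\begin{rem}
By conditioning, Theorem \ref{thm-loc} holds for random $v_0$ and $(A_t)$ with any joint
law, provided they are independent of the multipliers. In particular, the multipliers may
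contain further independent factors, such as random signs, which can be absorbed into $A_t$.
Systems with several components per site, each with its own multiplier, are covered by
listing the components along the ring and enlarging $r$. On $\Z$, with $v_0$ supported at
one point, the bound holds for all $T\ge1$: take $L=2rT+1$, and absorb bounded $T$ into $C$.
\end{rem}

\section{Singular vectors and Lyapunov vectors}\label{sec:lya}

\subsection{Singular vectors}
Let $\Pi=D_TA_T\cdots D_1A_1$. A leading right singular vector of $\Pi$ is an initial
perturbation that is amplified most in time $T$. Its normalized image is a leading left
singular vector. We take both to be $0$ if $\Pi=0$.

\begin{thm}\label{thm-sv}
There are $C,\kappa'>0$, depending only on $r$ and $M$, such that the following holds under
Hypothesis \ref{hyp1}. If $T\ge C\log L$ and $u$ is any measurable choice of a leading left
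or right singular vector of $\Pi$, then $\E\,\m_\eps(u)\le C\eps^{\kappa'}$ for all
$\eps>0$.
\end{thm}

\begin{proof}
We work on $\{\Pi\ne0\}$. Let $\pi(x)$ be the squared norm of row $x$ of
$\Pi/\|\Pi\|_{HS}$, where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. Let $g$ be an
independent standard Gaussian vector, and put $v=\Pi g/\|\Pi\|_{HS}$. Given $\Pi$, the
coordinate $v(x)$ is centered normal with variance $\pi(x)$. Also $|v|^2$ has the law of
$\sum_iw_ig_i^2$ with $w_i\ge0$ and $\sum_iw_i=1$. For $\tau>0$ it follows that
$\PP(|v|^2>1/\tau\mid\Pi)\le\tau$ and
$$
\PP(|v|^2<\tau\mid\Pi)\le e\prod_i(1+2w_i/\tau)^{-1/2}\le2\sqrt\tau .
$$
Fix a small absolute constant $\tau$. For each $x$, with conditional probability at least
$1/5$ we have both $\pi(x)\le v(x)^2\le4\pi(x)$ and $\tau\le|v|^2\le1/\tau$. On that event
$\tau\pi(x)\le\rho_v(x)\le4\pi(x)/\tau$. Theorem \ref{thm-loc}, with $v_0=g$, now gives
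\begin{equation}\label{rows}
\E\sum_x\pi(x)\1_{\{\pi(x)\le\eps\}}\le\frac5\tau\,\E\,\m_{4\eps/\tau}(\Pi g)\le C\eps^\kappa .
\end{equation}

Let $u$ be a leading left singular vector of unit length, with singular value $s$. Then
$s^2u(x)^2\le(\Pi\Pi^\top)(x,x)\le s^2$ for every $x$, so $u(x)^2\le\pi(x)/\max\pi$. At most
$\eps^{-1/2}$ sites have $\pi(x)>\sqrt\eps$. Therefore
$$
\m_\eps(u)\le\1_{\{\max\pi\le\eps^{\kappa/4}\}}
+\eps^{-\kappa/4}\sum_x\pi(x)\1_{\{\pi(x)\le\sqrt\eps\}}+\sqrt\eps .
$$
By \eqref{rows}, the right side has mean at most $C\eps^{\kappa^2/4}$ for $\eps\le1$.

For right singular vectors we apply the same argument to $\Pi^\top$. Let $D_0$ be an
independent diagonal matrix whose entries are independent with a fixed law in $\D$ supported
in $[1,2]$; enlarge $M$ if necessary. Then
$$
D_0\Pi^\top g=(D_0A_1^\top)(D_1A_2^\top)\cdots(D_{T-1}A_T^\top)\,D_Tg
$$
is a solution of a recursion of the form \eqref{main} at time $T$, with the independent
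initial vector $D_Tg$. Moreover $\m_\eps(\Pi^\top g)\le4\,\m_{4\eps}(D_0\Pi^\top g)$. So
\eqref{rows} holds for $\Pi^\top$ as well.
\end{proof}

\subsection{Coupled map lattices}
Let $\mathbb T=\R/2\pi\Z$, and let $F:\mathbb T^\Lambda\to\mathbb T^\Lambda$ be any $C^1$
map such that $F_x$ depends only on the coordinates within distance $r$ of $x$. Consider
\begin{equation}\label{cml}
X_t(x)=\varphi_{t,x}\big(F_x(X_{t-1})\big),
\end{equation}
where the $\varphi_{t,x}$ are independent copies of a random $C^1$ map
$\varphi:\mathbb T\to\mathbb T$.

\begin{hyp}\label{hyp2}
For every $z\in\mathbb T$, the conditional law of $\varphi'(z)$ given $\varphi(z)$ belongs
to $\D$ almost surely.
\end{hyp}

For example, let $\varphi(z)=z+\sigma(\xi\cos z+\xi'\sin z)$, where $\xi,\xi'$ are
independent standard normal variables. Then $\varphi(z)-z$ and $\varphi'(z)-1$ are
independent centered normal variables of variance $\sigma^2$. So Hypothesis \ref{hyp2} holds
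for every $\sigma>0$, with $M=M(\sigma)$. In this example a single orbit of \eqref{cml} has
the law of \eqref{cml0} with independent Gaussian noise added at each site.

Let $\Pi_{s,t}$ be the Jacobian of $X_t$ with respect to $X_s$. We recall the definition of
the Lyapunov vectors when $(X_t,\varphi_t)_{t\in\Z}$ is a stationary ergodic solution in
which the future noise is independent of the past. By the multiplicative ergodic theorem
\cite{Rue79}, $(\Pi_{0,T}^\top\Pi_{0,T})^{1/2T}$ converges almost surely, and the
eigenvalues of the limit are the exponentials of the Lyapunov exponents. The required
integrability of $\log^+\|\Pi_{0,1}\|$ holds because $\nabla F$ is bounded. The same theorem,
applied to the transposed matrices in reversed time, shows that
$(\Pi_{-T,0}\Pi_{-T,0}^\top)^{1/2T}$ converges to a matrix with the same eigenvalues. If the
top exponent is simple, the leading unit eigenvectors $u^+$ and $u^-$ of these two limits are
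defined up to sign. They are the leading forward and backward Lyapunov vectors. The vector
$u^-$ is the one studied in \cite{PP98}.

\begin{thm}\label{thm-cml}
Assume Hypothesis \ref{hyp2}. There are $C,\kappa'>0$, depending only on $r$ and $M$ and not
on $F$ or $L$, such that $\E\,\m_\eps(u)\le C\eps^{\kappa'}$ for all $\eps>0$ in each of
the following cases.
\begin{itemize}
\item[{\rm(i)}] The pair $(X_0,v_0)$ is independent of $(\varphi_{t,x})_{t\ge1}$,
$T\ge C\log L$, and $u$ is either $\Pi_{0,T}v_0$ or a leading left or right singular vector
of $\Pi_{0,T}$.
\item[{\rm(ii)}] The solution is stationary and ergodic, its top Lyapunov exponent is
simple, and $u$ is $u^+$ or $u^-$.
\end{itemize}
\end{thm}

\begin{proof}
By the chain rule, $\Pi_{t-1,t}=D_tA_t$ with $A_t=\nabla F(X_{t-1})$ and
$D_{t,x}=\varphi_{t,x}'(F_x(X_{t-1}))$. Given the past up to time $t-1$, the pairs
$(X_t(x),D_{t,x})$, $x\in\Lambda$, are independent, with laws determined by $X_{t-1}$. So
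the joint law can be generated by first sampling the Markov chain $(X_t)$, and then sampling
each $D_{t,x}$ independently from its conditional law given $X_{t-1}$ and $X_t(x)$.
Conditionally on $v_0$ and the whole orbit, Hypothesis \ref{hyp1} therefore holds. Part (i)
follows from Theorems \ref{thm-loc} and \ref{thm-sv}.

In case (ii), $u$ is, up to sign, the almost sure limit of leading singular vectors $u_T$ of
$\Pi_{0,T}$ or of $\Pi_{-T,0}$. Hence $\m_\eps(u)\le\liminf_T\m_{2\eps}(u_T)$. Fatou's lemma
and part (i) give the claim.
\end{proof}

\section{Short times and high dimensions}\label{sec:hig}
Neither the waiting time nor the restriction on the dimension can be dropped from Theorem
\ref{thm-loc}. Both examples below are standard; the second is the weak disorder regime of
\cite{IS88,Bol89}.

\begin{prop}
Let $v_0\equiv1$ and $D_{t,x}=\exp(\sigma\xi_{t,x}-\sigma^2/2)$, with independent standard
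normal $\xi_{t,x}$. Then $\mathcal N(v_T)\to\infty$ in probability as $L\to\infty$ in each of
the following cases.
\begin{itemize}
\item[{\rm(i)}] The lattice is $\Z/L\Z$, each $A_t$ is the identity, and
$T\le(\log L)/(8\sigma^2)$.
\item[{\rm(ii)}] The lattice is $(\Z/L\Z)^d$ with $d\ge3$, each $A_t$ is the transition
matrix of simple random walk, $\sigma$ is small, and $T=o(L)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $V$ be the number of sites and $Q=\E v_T(0)^4/(\E v_T(0)^2)^2$. Suppose that each
$v_T(x)$ is independent of all but at most $R$ of the coordinates of $v_T$. By Chebyshev's
inequality, $|v_T|^2\ge\frac12V\,\E v_T(0)^2$ with probability at least $1-4RQ/V$. The
expectation of $1/\mathcal N(v_T)$ on this event is at most $4Q/V$. So it suffices to check
that $RQ/V\to0$.

In case (i), $R=1$ and $Q=e^{4\sigma^2T}\le\sqrt L$. In case (ii), $R\le(4T+1)^d=o(V)$. For
$T<L/2$, the fourth moment equals $\E\exp(\sigma^2\sum_{i<j}I_{ij})$, where $I_{ij}$ counts
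the meetings before time $T$ of the $i$-th and $j$-th of four independent simple random
walks on $\Z^d$. By H\"older's inequality, $Q\le\E e^{6\sigma^2I_{12}}$. By transience,
$I_{12}$ is dominated by a geometric variable. Hence $Q$ is bounded for small $\sigma$.
\end{proof}

Some assumption on the noise is also necessary. If $A_t$ is the identity and
$D_{t,x}=\pm1$, a flat profile stays flat.

\section{Conclusion}\label{sec:con}
In one dimension, finite range and smooth independent multipliers are enough to localize the
dominant perturbation on a tight number of sites, at every time beyond order $\log L$. The
signs, sizes and correlations of the couplings play no role. This proves dynamic localization,
in the sense of the participation number, for the noisy systems \eqref{main} and
\eqref{cml}.

Several parts of the picture in \cite{PP98} are not proved here. We do not show that the
dominant sites form a single cluster, and we obtain no Kardar--Parisi--Zhang exponents. Our
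constants deteriorate rapidly as the noise tends to zero, so deterministic systems are not
covered. Nor are discrete multipliers or purely additive noise. Whether Theorem
\ref{thm-loc} holds for arbitrary matrices in dimension two is also left open.

\section{Appendix: Estimates for a single multiplier}
\begin{proof}[Proof of Lemma \ref{lem-one}]
(i) Condition \eqref{class} gives $\E D^4\le M$ and $\sup q^2\le\int2|qq'|\le M$. Hence
$\PP(|\alpha D+\beta|\le u|\alpha|)\le2Mu$ for $\alpha\ne0$ and $u>0$. Integrating this bound
gives the estimate of the negative moment. Taking $u=1/(4M)$ shows that
$|\alpha D+\beta|\ge|\alpha|/(4M)$ with probability at least $1/2$. This gives the lower
bounds on $\E|\alpha D+\beta|^\lambda$ and $\Var D$, as well as
$\E\,G(\alpha D+\beta)\ge c\,G(\alpha)$. Finally, $G(\alpha D)\le(1+D^2)G(\alpha)$, so
$\E\,G(\alpha D)\le C\,G(\alpha)$.

(ii) The density of $\xi$ is bounded by $C$. If $P$ is a monic quadratic polynomial, the set
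$\{z\in\R:|P(z)|\le u^2\}$ lies within distance $u$ of the two roots, so it has measure at
most $4u$. Hence $\E|P(\xi)|\ge b$ for some $b=b(M)\in(0,1]$. In other words, the
$L^1$ distance from $\xi^2$ to the span of $1$ and $\xi$ is at least $b$. The Hahn--Banach
theorem gives $\phi$ with $|\phi|\le1$, $\E\phi(D)=\E[\phi(D)\xi]=0$ and
$\E[\phi(D)\xi^2]\ge b$. Multiplying $\phi$ by a number in $(0,1]$ gives equality.

(iii) Let $\|\cdot\|_*$ be the norm of $L^2((1+z^2)dz)$, and let
$\mathcal L=\frac12+z\frac d{dz}$. Then $\partial_aq_a=(\mathcal Lq)_a$ and
$\partial_a^2q_a=(\mathcal L^2q)_a$. For $|a|\le1$, the dilation $q\mapsto q_a$ has norm at
most $e$ in this space. By \eqref{class}, the functions $q$, $\mathcal Lq$ and
$\mathcal L^2q$ have norm at most $C$. Taylor's formula gives
$$
\|q_{\pm a}-q\|_*\le C|a|,\qquad\|q_a+q_{-a}-2q\|_*\le Ca^2 .
$$
Now use the identity
$$
q_aq_{-a}-q^2=q\,(q_a+q_{-a}-2q)+(q_a-q)(q_{-a}-q)
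$$
and the Cauchy--Schwarz inequality. We get
$$
\E\big[(1+D^2)(1-\chi(D))\big]\le\int(1+z^2)\,|q_aq_{-a}-q^2|\,dz\le Ca^2 .
$$
By (i), $|\alpha|+|\beta|\le C\|\alpha D+\beta\|_\lambda$. Hence
$|\alpha z+\beta|^\lambda\le C(1+z^2)\,\E|\alpha D+\beta|^\lambda$ for all $z$. Combining
the last two estimates gives
$\E[|\alpha D+\beta|^\lambda(1-\chi(D))]\le Ca^2\,\E|\alpha D+\beta|^\lambda$, which is (iii).
\end{proof}

\end{document}
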